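# The spectral gap of Swendsen–Wang dynamics at the discontinuous transition in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $q\ge5$ we determine, up to logarithmic factors, the spectral gap of the Swendsen–Wang (SW) dynamics for the critical $q$-state Potts model on the $L\times L$ square lattice with free boundary. It is of order $1/L$. For the single-bond (SB) dynamics of the random-cluster model it is of order $1/L^3$. The lower bounds rest on an infinitesimal star–triangle identity and on a comparison of SW with local dynamics that loses only logarithms.

## 1. Introduction and results

The $q$-state Potts model on a graph $(V,E)$ gives a coloring $\sigma\in\{1,\dots,q\}^V$ a probability proportional to $e^{\beta|E(\sigma)|}$, where $E(\sigma)$ is the set of monochromatic edges. A step of the *Swendsen–Wang dynamics* $P_{\rm SW}$ keeps each monochromatic edge with probability $p=1-e^{-\beta}$ and gives the resulting components independent uniform colors. We write $\lambda(P)$ for the spectral gap of a transition matrix $P$.

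On the square lattice $\mathbb Z_L^2$ with $n=L^2$ vertices, Ullrich [U, Thm. 5.9] proved that $\lambda(P_{\rm SW})$ is at least $c_\beta/n$ for $\beta<\beta_c=\log(1+\sqrt q)$ and at least $c_\beta/(n^2\log n)$ for $\beta>\beta_c$. At $\beta_c$ his theorem covers only $q=2$. Sharper off-critical results are in [BS, BCSV].

At $\beta_c$, Gheissari and Lubetzky [GL] bounded the inverse gap by a polynomial for $q=3$ and by $L^{O(\log L)}$ for $q=4$. For $q\ge5$ the transition is discontinuous [DGHMT]. They showed that the inverse gap is then exponentially large on the torus, while on $\mathbb Z_L^2$ it is at most $\exp(L^{o(1)})$ for sufficiently large $q$. This is the best published bound on $\mathbb Z_L^2$ that we know. We find the exponent in the whole discontinuous range.

**Theorem 1.1.** *For every integer $q\ge5$ there are $c,C>0$ such that, at $\beta=\beta_c$ and for all $L\ge2$, the SW dynamics on $\mathbb Z_L^2$ satisfies*
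$$\frac{c}{L\log^{20}L}\le\lambda(P_{\rm SW})\le\frac{C\log^7L}{L}.$$

We first prove the corresponding result for the single-bond dynamics $\tilde P_{\rm SB}$ of [U], which extends [U, Thm. 5.10].

**Theorem 1.2.** *Under the same assumptions,*
$$\frac{c}{L^3\log^5L}\le\lambda(\tilde P_{\rm SB})\le\frac{C\log^6L}{L^3}.$$
*Moreover, the random-cluster heat-bath dynamics that updates each edge at rate one mixes in time $CL^2\log^5L$.*

The powers of the logarithms are not optimized, and we cannot remove them. We prove nothing for $q\le4$.

The closest related problem is the low-temperature Ising model with plus boundary condition. There the droplet picture of Huse and Fisher [HF] suggests a gap of order $1/L$. Bodineau and Martinelli [BM] proved the upper bound up to logarithms, and our test function is modeled on theirs. Ganguly and Gheissari [GG] recently proved polynomial mixing, with an unspecified exponent.

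Several other ideas are borrowed. The gradual release of a boundary in a monotone dynamics appears in [MT, GG]. Lemma 3.1 is an infinitesimal form of the star–triangle relation [B], which is used in [DLM] to move rows through a random-cluster configuration. Lemma 4.3 is a one-block estimate in the spirit of [GPV].

## 2. Detailed introduction

### 2.1. The models

Throughout, $q\ge5$ is an integer and $p=\sqrt q/(1+\sqrt q)$. Positive constants $c,C$ depend only on $q$. Distances and diameters are taken in the maximum norm, and $Q_r(x)$ is the ball of radius $r$ around $x$. Edges and faces are identified with their centers. The *size* of a rectangle is the number of vertices on its longer side.

A configuration on a finite graph $G$ is a set $\omega$ of *open* edges, and $\omega_e=\mathbf 1(e\in\omega)$. Its components are *clusters*. For a vertex set $U$, the random-cluster measure $\mu_G^U$ gives $\omega$ the weight $\sqrt q^{\,|\omega|}q^{\#\text{clusters}}$, where the vertices of $U$ are identified (*wired*). The *free* measure is $\mu_G=\mu_G^\varnothing$. We use the following standard facts [G].

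- Increasing functions are positively correlated (FKG), and $\mu^U_G$ increases stochastically with $G$ and $U$.
- Given the clusters of a vertex set containing $U$, the remaining graph carries its free measure.
- Changing one edge changes a probability by a bounded factor. Identifications among $j$ vertices change it by at most $q^j$.
- On a planar graph, the dual edges $e^*$ of the closed edges form a random-cluster configuration with the same parameters.

*Interfaces* are the loops that separate clusters from dual clusters. An open path runs along one side of an interface and a dual path along the other. An annulus crossed by both an open and a dual path is crossed by an interface.

### 2.2. The dynamics

Let $\mathsf E_F$ be the conditional expectation given the edges outside $F$. Given the other edges, $e$ is open with probability $p$ if its endvertices are connected without $e$, and with probability $1-p$ otherwise. The heat-bath dynamics has generator $\mathcal L=\sum_e(\mathsf E_e-\mathrm{Id})$, semigroup $H_t$ and Dirichlet form
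$$\mathcal E(f,g)=p(1-p)\sum_e\mu(\nabla_ef\,\nabla_eg),\qquad \nabla_ef=f(\omega\cup e)-f(\omega\setminus e).$$
We put $\mathcal E(f)=\mathcal E(f,f)$, and superscripts indicate the graph or the wiring. Let $\gamma_L$ be the gap of $\mathcal L$ on $\mathbb Z_L^2$.

Using common clocks and uniform variables couples these chains monotonically in the initial state, in $G$ and in $U$. Let $\tau(L)$ be the least time at which, on every free rectangle of size at most $L$, the chains from the full and the empty configuration differ with probability at most $e^{-L}$. This probability is submultiplicative in time, so
$$\gamma_L\ge L/\tau(L).\tag{2.1}$$

### 2.3. Known results

**Theorem 2.1** ([DGHMT, Thm. 1.2] and monotonicity). *Under the free measure on any finite subgraph of $\mathbb Z^2$, a given vertex is connected to distance $r$ with probability at most $e^{-cr}$.*

Let $\eta\in[0,1]$ be an increasing function of the clusters of a vertex set $X$. If an induced subgraph $G'\subset G$ contains all vertices of $G$ within distance $r$ of $X$, then revealing the clusters of $G\setminus G'$ gives
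$$0\le\mu_G(\eta)-\mu_{G'}(\eta)\le|X|e^{-cr}.\tag{2.2}$$

**Theorem 2.2** (chessboard estimate [FILS]). *Let a discrete torus be tiled by a grid of $n_0$ equal rectangles, with an even number in each direction. Let $A_1,\dots,A_j$ be events on the edges of distinct tiles. Let $\hat A_i$ be the event that all images of $A_i$ under repeated reflection in the sides of the tiles occur. Then $\mu(\bigcap A_i)\le\prod\mu(\hat A_i)^{1/n_0}$.*

This applies because $q$ is an integer. In the Edwards–Sokal coupling, the two halves of the torus are independent mirror copies given the colors and edges on the reflection lines.

**Theorem 2.3** ([U, Lemmas 2.6, 2.7 and Thm. 4.8]). *On $\mathbb Z_L^2$, which has $m=2L(L-1)$ edges,*
$$\frac{\gamma_L}{qm}\le\lambda(\tilde P_{\rm SB})\le\frac{\gamma_L}m,\qquad \lambda(P_{\rm SW})\le8m\log m\;\lambda(\tilde P_{\rm SB}).$$

## 3. Comparison with a moving wall

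In this section we bound the dynamics from above by equilibrium measures whose wired part retreats.

Let $R=\{0,\dots,A\}\times\{0,\dots,B\}$ with $1\le A,B<N$. A *wall* is a set $U=\{(x,y)\in R:x\le w(y)\}$ with $0\le w(y)\le A$ and $w(y)-w(y+1)\in\{0,1\}$. The largest wall is $R$, and the smallest is the left side $U_*$. A vertex $v\in U$ is *removable* if $U\setminus v$ is a wall. We write $\mu=\mu_R^U$, and connections may use the wiring.

### 3.1. A local identity

Call $g$ *balanced* on a set $F$ of at most four edges if $|g|\le C$ and $\mathsf E_Fg=0$. Its *drift* is $\mathsf E_F(g\,|\omega\cap F|)$. We write $f\simeq f'$ if $f-f'$ is a constant plus a sum of balanced functions, where each edge lies in at most $C$ of the sets $F$ and at most $CN$ terms have non-zero drift.

Each vertex $v$ has four *corners* $\nearrow,\searrow,\nwarrow,\swarrow$. A corner consists of the horizontal and the vertical edge at $v$ in that direction, as far as they belong to $R$. Its indicator $h$ equals one if some open edge of the corner has its other endvertex connected to $v$ without the edges of the corner. Each $h$ is increasing.

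**Lemma 3.1.** *Let $\kappa=p(2-p)/(2p-1)$. For a corner with two edges $a=vx$ and $b=vy$, the function*
$$\mathbf 1(x\leftrightarrow y)+h-1-\kappa(\omega_a+\omega_b-1)\tag{3.1}$$
*is balanced on $\{a,b\}$.*

*Proof.* We distinguish which of $v,x,y$ are connected without $a,b$. Up to symmetry there are four cases.

| connected | law of $\omega_a,\omega_b$ | $\mathbf 1(x\leftrightarrow y)+h-1$ | its mean | mean of $\omega_a+\omega_b-1$ |
|---|---|---|---|---|
| none | independent, means $1-p$ | $\omega_a\omega_b-1$ | $-p(2-p)$ | $1-2p$ |
| all | independent, means $p$ | $\omega_a\vee\omega_b$ | $p(2-p)$ | $2p-1$ |
| $v,x$ | independent, means $p$ and $1-p$ | $\omega_a+\omega_b-1$ | $0$ | $0$ |
| $x,y$ | $00$ and $11$ equally likely | $0$ | $0$ | $0$ |

In each case (3.1) has mean zero. ∎

For a face $z$, let $g_z$ be the sum of (3.1) over its two corners pointing right, minus the sum over its two corners pointing left. It is balanced on the four edges of $z$. Let $o_z$ be its drift, and put
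$$O=\sum_zo_z.$$
Note that $o_z$ is a fixed bounded function of the partition that the other edges induce on the four vertices of $z$. This function changes sign under the left–right reflection.

**Lemma 3.2.** *There is an increasing function $\Xi$ with $\sum_zg_z\simeq\sum_{v\text{ removable}}h_v^\nearrow+\Xi$.*

*Proof.* Let $\zeta_e$ indicate that $e$ is open and that its endvertices are connected without it. For a corner with only one edge $e$ we have $h=\zeta_e$. Put
$$D_v=h_v^\nearrow+h_v^\searrow-h_v^\nwarrow-h_v^\swarrow.$$
If $v\notin U$, opposite corners have the same indicator, namely that of an open cycle using one edge of each. Thus $D_v=0$.

In $g_z$ the terms $\mathbf 1(x\leftrightarrow y)$ cancel, and the edge terms give $2\kappa$ times the right edge minus the left edge. These telescope along rows. In $\sum_vD_v$ the one-edge corners cancel along the top and the bottom. They contribute $2\zeta_e$ for each edge of the right side and $-2\zeta_e$ for each edge of the left side. Hence
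$$\sum_zg_z=\sum_{v\in U}D_v+2\sum_{e\text{ on the right}}(\kappa\omega_e-\zeta_e)-2\sum_{e\text{ on the left}}(\kappa\omega_e-\zeta_e).$$
Now $\mathsf E_e(\kappa\omega_e-\zeta_e)$ is a constant plus $p(1-p)$ times the indicator that the endvertices of $e$ are connected without $e$. It is increasing, and it is constant on the wired left side. It remains to treat $\sum_{v\in U}D_v$.

Edges inside $U$ are loops, open with probability $p$ independently of everything else. If $v\in U$ has four neighbors in $U$, then $D_v$ is a function of four loops and is odd under exchanging the horizontal ones. So it is balanced with zero drift.

At most $CN$ vertices of $U$ remain, including all removable ones. For such a vertex $v$, the edges $e_\leftarrow,e_\downarrow$ are loops or missing, so $h_v^\swarrow\simeq0$. The term $h_v^\nearrow$ is increasing. Moreover,
$$h_v^\searrow=\omega_{e_\downarrow}\vee\zeta_{e_\rightarrow}\simeq(1-p)\zeta_{e_\rightarrow}$$
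if $e_\downarrow$ exists, and $h_v^\searrow=\zeta_{e_\rightarrow}$ otherwise. These are increasing too.

Finally, $h_v^\nwarrow\simeq0$ unless $v$ has an upper neighbor $y\notin U$. In that case $v$ is not on the left side, and $h_v^\nwarrow\simeq(1-p)\zeta_{vy}$. The left neighbor $v'$ of $y$ belongs to $U$ and contributes $h_{v'}^\searrow\simeq(1-p)\zeta_{v'y}$. After wiring, $vy$ and $v'y$ are parallel edges, so $\zeta_{v'y}-\zeta_{vy}$ is balanced on them. Thus each negative term is cancelled by its own positive term. ∎

### 3.2. The result

Let $u\ge0$ be increasing and $0<\theta\le1/N$. Put
$$\Phi=u^2e^{\theta|\omega|},\qquad I=\sum_e\mu\big(e^{\theta|\omega|}\nabla_e(u^2)\big),\qquad J=\sum_e\mu\big(e^{\theta|\omega|}(\nabla_eu)^2\big).$$

**Lemma 3.3.**
$$\sum_{v\text{ removable}}\big(\mu^U(\Phi)-\mu^{U\setminus v}(\Phi)\big)\le C\big(I+\theta N\mu(\Phi)+\theta|\mu(\Phi O)|\big).$$

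*Proof.* Let $g$ be balanced on $F$ with drift $o$. Replace $u^2(\omega)$ by $u^2(\omega\setminus F)$, one edge at a time, and expand $e^{\theta|\omega\cap F|}$ to first order. The term of order zero vanishes, and we get
$$|\mu(\Phi g)-\theta\mu(\Phi o)|\le C\sum_{e\in F}\mu\big(e^{\theta|\omega|}\nabla_e(u^2)\big)+C\theta^2\mu(\Phi).$$
Put $\Delta=C(I+\theta N\mu(\Phi))$. Since $\theta^2N^2\le\theta N$, the relation $f\simeq f'$ implies $|\mathrm{Cov}(\Phi,f-f')|\le\Delta$. Also $|\mu(\Phi\sum g_z)-\theta\mu(\Phi O)|\le\Delta$. By Lemma 3.2 and FKG,
$$\sum_{v\text{ removable}}\mathrm{Cov}(\Phi,h_v^\nearrow)\le\theta|\mu(\Phi O)|+2\Delta.\tag{3.2}$$

Let $v$ be removable. Then $\chi_v=(1-\omega_{e_\leftarrow})(1-\omega_{e_\downarrow})(1-h_v^\nearrow)$ indicates that no open path joins $v$ to $U\setminus v$, where missing edges count as closed. The density of $\mu^{U\setminus v}$ with respect to $\mu^U$ is proportional to $1+(q-1)\chi_v$. By FKG,
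$$\mu^U(\Phi)-\mu^{U\setminus v}(\Phi)\le(q-1)\,\mathrm{Cov}(\Phi,-\chi_v).$$
Averaging over the loops gives $-\chi_v\simeq a_vh_v^\nearrow$ with $0\le a_v\le1$. Now apply (3.2). ∎

Call $\ell\ge N$ *admissible for $N$* if
$$|\mu(\Phi O)|\le\ell\,\big(\mu(\Phi)+\mathcal E(\sqrt\Phi)\big)\tag{3.3}$$
for all $R$ and $U$ as above and all $\Phi>0$ with $\max\Phi\le e^{6N}\min\Phi$. Trivially $CN^2$ is admissible.

**Theorem 3.4.** *Let $\ell$ be admissible for $N$ and let $0<\varepsilon<1$. There is $C_\varepsilon$, depending only on $q$ and $\varepsilon$, such that for $t\ge C_\varepsilon N\ell$ and every increasing $\varphi\in[0,1]$, the free dynamics on $R$ satisfies*
$$\max_\omega\,(H_t\varphi(\omega))^2\le Ce^{\varepsilon N}\big(\mu^{U_*}(\varphi)+e^{-N}\big).$$

*Proof.* Let $\theta=\varepsilon/\ell$ and $\rho=c_1\theta$ with $c_1$ small. Define a random wall $U_t$ by starting from $R$ and deleting each removable vertex at rate $\rho$.

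A vertex $(x,y)$ with $x\ge1$ becomes removable once $(x+1,y)$, $(x,y+1)$ and $(x+1,y-1)$ are absent. These have larger values of $2x+y$. So the time to reach $U_*$ is a maximum of at most $N^24^{3N}$ sums, each of at most $3N$ independent exponential variables of rate $\rho$. Hence $\mathbb P(U_T\ne U_*)\le e^{-N}$ for $T=CN/\rho$.

Let $u_t=H_{T-t}\varphi+e^{-N}$, which is increasing in $\omega$. Put $\Phi_t=u_t^2e^{\theta|\omega|}$ and $\Psi(t)=\mathbb E\,\mu^{U_t}(\Phi_t)$. Wiring raises the opening probabilities, so $\partial_tu=-\mathcal Lu\ge-\mathcal L^Uu$. We have
$$\nabla_e(ue^{\theta|\omega|})=e^{\theta|\omega\setminus e|}\big(\nabla_eu+(e^\theta-1)u(\omega\cup e)\big)$$
and $2u(\omega\cup e)\nabla_eu\ge\nabla_e(u^2)$. Therefore
$$\mu^U(\partial_t\Phi)\ge2\mathcal E^U(u,ue^{\theta|\omega|})\ge c(J+\theta I).$$
The same product rule gives $\mathcal E^U(\sqrt\Phi)\le CJ+C\theta^2N^2\mu^U(\Phi)$. By Lemma 3.3 and (3.3),
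$$\Psi'\ge\mathbb E\Big[c(J+\theta I)-C\rho\big(I+\varepsilon J+\varepsilon\mu^{U_t}(\Phi_t)\big)\Big]\ge-C\varepsilon\rho\Psi,$$
provided $c_1$ is small. Since $\theta|\omega|\le2\varepsilon N$,
$$\Psi(0)\le e^{C\varepsilon N}\Psi(T)\le Ce^{C\varepsilon N}\big(\mu^{U_*}(\varphi)+e^{-N}\big).$$

The initial measure $\mu^R$ is the product measure with parameter $p$. The free dynamics is dominated by the fully wired one, which updates edges independently. At time $s=\log(2N^2)$, the latter, started from the full configuration, has density at most $e$ with respect to $\mu^R$. So $H_{s+T}\varphi\le e\,\mu^R(u_0)\le e\sqrt{\Psi(0)}$. Rescale $\varepsilon$, and note that $\max H_t\varphi$ decreases in $t$. ∎

## 4. Local dynamics on the square lattice

We apply Theorem 3.4 twice. The trivial value of $\ell$ gives a polynomial bound. Using this bound in boxes of logarithmic size then gives an almost optimal $\ell$.

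### 4.1. A recursion

**Lemma 4.1.** *Let $\ell(N)$ be $CN^2$ or $CN\log^5N$. If $\ell(N)$ is admissible for every $N\ge2$, then $\tau(L)\le C'L\,\ell(L)$ for $L\ge2$. In particular, $\tau(L)\le C'L^3$.*

*Proof.* Fix a small $\delta>0$, let $L$ be large, and put $r=\lfloor\delta L\rfloor$ and $t=\tau(4r)$. Let $\Lambda$ be a rectangle of size at most $L$ and $e$ one of its edges. Let $d(s)$ be the probability that the two extremal chains differ at $e$ at time $s$. We claim that
$$d(T+t)\le e^{-c\delta L}\quad\text{for }T=C_\delta L\,\ell(L),\tag{4.1}$$
with $c$ independent of $\delta$.

This is clear if $\Lambda$ has size at most $4r$. It is also clear if $\Lambda$ is a path, since the edges are then independent. Otherwise we may assume by symmetry that $e$ is at distance more than $r$ from the left side.

Extend $\Lambda$ to the left by $C_2L$ columns to get a rectangle $R$ of size at most $N=(C_2+1)L$. Let
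$$\varphi=H_t^\Lambda\omega_e-H_t^\Lambda\omega_e(\varnothing),\qquad\Lambda'=\Lambda\cap Q_r(e)=R\cap Q_r(e).$$
By monotonicity, $d(T+t)\le\max H_T^R\varphi$. Monotonicity, stationarity of $\mu_R$ and (2.2) give
$$\mu_R(\varphi)\le\mu_R(\omega_e)-H_t^{\Lambda'}\omega_e(\varnothing)\le\mu_R(\omega_e)-\mu_{\Lambda'}(\omega_e)+e^{-4r}\le Ce^{-cr}.$$
Revealing the cluster of $U_*$, we find
$$\mu_R^{U_*}(\varphi)\le\mu_R(\varphi)+\mu_R^{U_*}(U_*\leftrightarrow\Lambda)\le\mu_R(\varphi)+q^LLe^{-cC_2L}.$$
Choose $C_2$ so that the last term is at most $e^{-L}$. Theorem 3.4, with $\varepsilon$ a small multiple of $\delta$, proves (4.1).

A union bound over $e$ and submultiplicativity now yield
$$\tau(L)\le\frac C\delta\big(C_\delta L\,\ell(L)+\tau(4r)\big),$$
with $C$ independent of $\delta$. Since $4r\,\ell(4r)\le16\delta^2L\,\ell(L)$, the lemma follows by induction once $16C\delta\le1/2$. ∎

### 4.2. Technical lemmas

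Let $k=\lceil C_0\log N\rceil$ with $C_0$ large. We may assume that $N$ is large.

A *tile* is a translate of $[0,k]\times[0,6k]$ or $[0,6k]\times[0,k]$ by a vector in $k\mathbb Z^2$. It is *split* if its long sides are joined inside it both by an open path and by a dual path.

Every interface arc of diameter at least $3k$ meets a split tile. Indeed, shorten the arc until its diameter is $3k$. It then crosses some tile in the short direction, overshooting both long sides by $k/2$ and staying $k/2$ away from the short sides. The two paths along it cross that tile too.

**Lemma 4.2.** *Let $U$ be a wall in $R$ or the empty set, and let $Y$ be the number of split tiles in $R\setminus U$. For every $\Phi>0$,*
$$\mu^U(\Phi Y)\le\Big(CN+\log\frac{\max\Phi}{\min\Phi}\Big)\mu^U(\Phi).$$

*Proof.* By Jensen's inequality it suffices to prove $\mu^U(e^Y)\le e^{CN}$. Embed $R$ in a torus whose side $M\in(N,2N]$ is divisible by $12k$. As $R\setminus U$ has at most $CN$ boundary vertices, we may pass to the torus measure at the cost of a factor $e^{CN}$.

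The tiles form twelve tilings. Fix one, say with vertical long sides. The event that a tile is split is a union of at most $Ck^4$ events $A$ in which the ends of the two paths are prescribed. On $\hat A$ the paths join up, so every row of tiles contains an open path and a dual path around the torus.

Cut the torus open along tile sides, which costs a factor $q^{4M}$. Taking every second row, we see $M/(12k)$ distinct clusters crossing a free box. Revealing clusters one after another and using Theorem 2.1 gives
$$\mu(\hat A)\le q^{4M}\big(Me^{-c(M-1)}\big)^{M/(12k)}.$$
There are $M^2/(6k^2)$ tiles. By Theorem 2.2, any $j$ given tiles are all split with probability at most $(Ck^4e^{-ck})^j\le M^{-3j}$. Hence the number $Y'$ of split tiles in this tiling satisfies $\mu(e^{12Y'})\le(1+e^{12}M^{-3})^{M^2}\le2$. Hölder's inequality combines the twelve tilings. ∎

For a face $z$, let $\mathcal D_z$ be the event that no open path from $Q_{10k}(z)$ leaves $Q_{20k}(z)$. Let $\mathcal D_z^*$ be the same event for dual paths.

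If both fail, an interface crosses the annulus. If both hold, an open and a dual circuit surround its inner square, and so does an interface between them. Consequently,
$$\mathbf 1_{\mathcal D_z}+\mathbf 1_{\mathcal D_z^*}=1\quad\text{unless $Q_{40k}(z)$ contains a split tile.}\tag{4.2}$$

**Lemma 4.3.** *The number $CN\log^5N$ is admissible for $N$.*

*Proof.* Faces with all vertices in $U$ have $o_z=0$ by reflection. Among the others, at most $CNk^2$ fail to satisfy $Q_{40k}(z)\subset R\setminus U$. Fix a face that satisfies it.

Reveal the clusters of the vertices outside $Q_{20k}(z)$. On $\mathcal D_z$, what remains is the free measure on a graph $G$ between $Q_{10k}(z)$ and $Q_{20k}(z)$.

The function $o_z$ is a fixed linear combination of increasing indicators $\eta$, each stating that the partition of the vertices of $z$ is at least as coarse as a given one. The dynamics on $G$ lies between those on the two squares. Let $t=\tau(41k)\le Ck^3$. By (2.2), $H_t^G\eta$ is uniformly within $Ce^{-ck}$ of $\mu_{Q_{10k}(z)}(\eta)$. The mean of $o_z$ on that square vanishes by reflection. Thus $\|H_t^Go_z\|_\infty\le N^{-2}$.

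From
$$\mu_G(\Phi o_z)=\mu_G(\Phi H_t^Go_z)+\int_0^t\mathcal E^G(\Phi,H_s^Go_z)\,ds$$
we obtain
$$|\mu(\Phi o_z\mathbf 1_{\mathcal D_z})|\le N^{-2}\mu(\Phi)+Ck^3\sum_{e\in Q_{21k}(z)}\mu(|\nabla_e\Phi|).$$

The same bound holds for $\mathcal D_z^*$. On that event, by planarity, $o_z$ is an odd function of the partition that dual paths avoiding $z$ induce on the four neighboring faces. So the argument applies to the dual configuration.

Summing over $z$ and using (4.2) gives
$$|\mu(\Phi O)|\le CNk^2\mu(\Phi)+Ck^2\mu(\Phi Y)+Ck^5\sum_e\mu(|\nabla_e\Phi|).$$
By Cauchy–Schwarz the last sum is at most $CN\sqrt{\mu(\Phi)\mathcal E(\sqrt\Phi)}$. Lemma 4.2 now gives (3.3). ∎

### 4.3. Proof of Theorem 1.2

Lemmas 4.1 and 4.3 give $\tau(L)\le CL^2\log^5L$, which bounds the mixing time. By (2.1),
$$\gamma_L\ge\frac c{L\log^5L}.\tag{4.3}$$

For the upper bound let $N=L$ be large and let $\mu$ be the free measure on $\mathbb Z_L^2$. There are $a\in[L^2/2,L^2]$ faces $z$ with $Q_{40k}(z)$ inside the box. Let $W$ be the number of them for which $\mathcal D_z$ fails.

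Theorem 2.1 gives $\mu(W=0)\ge0.99$. If the boundary is wired, the same theorem for the dual gives $W=a$ with probability at least $1/2$. Hence $\mu(W=a)\ge q^{-4L}/2$.

Put $f=e^{sW}$ with $s=5\log q/L$. Then $\mu(f^2)\ge q^L/2$ and $\mu(f)\le1+0.1\sqrt{\mu(f^2)}$. Thus $\mathrm{Var}(f)\ge\mu(f^2)/2$.

Always $|\nabla_eW|\le Ck^2$. If $\nabla_eW\ne0$, then both an open and a dual path lead from $e$ to distance $5k-2$, so a split tile lies within distance $Ck$ of $e$. Therefore $\sum_e(\nabla_eW)^2\le Ck^6Y$. By Lemma 4.2,
$$\mathcal E(f)\le Cs^2k^6\mu(f^2Y)\le\frac{Ck^6}L\,\mu(f^2).$$
So $\gamma_L\le C\log^6L/L$. Theorem 2.3 completes the proof, and it also gives the upper bound in Theorem 1.1. ∎

## 5. Comparison with Swendsen–Wang dynamics

The general comparison in [U] loses a factor of order $L^2$. To avoid this loss, we show that large clusters can be removed without repeatedly joining or separating clusters that touch in many places.

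Let $L$ be large, $k=\lceil C_0\log L\rceil$, and $\mu$ the free measure on $\mathbb Z_L^2$. Edges outside the box count as closed, so there is one infinite dual cluster. Put $\lambda=\lambda(P_{\rm SW})$ and $\gamma=\min(\gamma_L,\gamma_{L-1})$. We may assume $\lambda\le1/2$.

Let $\nu$ be the Edwards–Sokal coupling, in which $\sigma$ colors the clusters of $\omega\sim\mu$ independently and uniformly. The matrix $P_{\rm SW}$ is the product of the two conditional expectations of $\nu$. Take an eigenfunction $g(\sigma)$ for the eigenvalue $1-\lambda$, with mean zero and variance one, and put $f(\omega)=\nu(g\mid\omega)$. Then
$$\nu\big((f-g)^2\big)=\lambda,\qquad\mathrm{Var}(f)=\mu(f^2)=1-\lambda.\tag{5.1}$$
Note that $f$ depends only on the partition of the vertices into clusters.

### 5.1. Technical lemmas

Fix a large absolute constant $C_3$. Call $e$ *light* if, in $\omega\setminus e$, its endvertices are connected or their two clusters are joined by at most $C_3k^2$ edges of the lattice. Put
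$$\mathcal E_\circ=\sum_e\mu\big((\nabla_ef)^2\,\mathbf 1(e\text{ light})\big).$$

**Lemma 5.1.** $\mathcal E_\circ\le Ck^2\lambda$.

*Proof.* If the endvertices of $e$ are connected without $e$, then $\nabla_ef=0$. If a closed edge $e$ joins distinct clusters $P,P'$, then $\nabla_ef=\nu(g\,\xi_{PP'}\mid\omega)$ with $\xi_{PP'}=q\mathbf 1(\sigma_P=\sigma_{P'})-1$.

Given $\omega$, the variables $\xi_{PP'}$ are centered and pairwise orthogonal, with variance $q-1$. By Bessel's inequality, the sum of $(\nabla_ef)^2$ over closed light edges is at most $C_3k^2(q-1)\mathrm{Var}(g\mid\omega)$. Each edge is closed with conditional probability at least $1-p$, so (5.1) gives the claim. ∎

For an edge $b$, let $\mathcal M_b$ be the event that $Q_{3k}(b)$ contains an entire cluster or dual cluster of diameter at least $k/3$.

**Lemma 5.2.** $\sum_b\mu(f^2\mathbf 1_{\mathcal M_b})\le Ck^5\mathcal E_\circ+L^{-3}$.

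*Proof.* Reveal the clusters of the vertices outside $Q_{3k}(b)$. The remaining graph $G$ carries the free measure, and all its edges are light. Let $\mathcal M$ be the increasing event that $G$ has a cluster of diameter at least $k/3$.

Let $t=\tau(7k)\le Ck^3$. Comparison with the free dynamics on the square gives $H_t^G\mathbf 1_{\mathcal M}\le Ck^2e^{-ck}\le L^{-6}$ everywhere. By Jensen's inequality and reversibility,
$$\mu_G\big((H_t^Gf)^2\mathbf 1_{\mathcal M}\big)\le\mu_G\big(f^2H_t^G\mathbf 1_{\mathcal M}\big)\le L^{-6}\mu_G(f^2).$$
The spectral theorem gives $\mu_G((f-H_t^Gf)^2)\le t\,\mathcal E^G(f)$. Hence
$$\mu_G(f^2\mathbf 1_{\mathcal M})\le2t\,\mathcal E^G(f)+2L^{-6}\mu_G(f^2).$$

Dual clusters are treated in the same way, and the edges updated there are again light. Indeed, if such an edge joins two distinct clusters, then a dual circuit in $Q_{3k}(b)$ surrounds one of them. Now average and sum over $b$. ∎

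A cluster or dual cluster is *large* if its diameter is at least $k$. We regard it as a plane graph $P$. A *chord* of $P$ is an edge of its lattice that is not in $P$ but has both endvertices in $P$. A chord $e$ is *short* if it lies on a circuit of $P\cup e$ of diameter at most $k$, and *long* otherwise.

A cluster is *simple* if

1. all its bounded faces have diameter at most $k$, and
2. it has at most $60k^2$ long chords.

A dual cluster is *simple* if it is finite and satisfies condition 1. Note that a bounded face of diameter $d$ is lined by a cluster of the other type, of diameter $d-1$.

Let $\mathcal B$ be the event that there is a large primal cluster. By Theorem 2.1, $\mu(\mathcal B)\le1/2$. Let $\mathcal T$ be the event that there is a large simple cluster, primal or dual.

**Lemma 5.3.** $\mu(f^2\mathbf 1_{\mathcal T})\le C\gamma^{-1}\big(\mathcal E_\circ+k^2\sum_b\mu(f^2\mathbf 1_{\mathcal M_b})\big)$.

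*Proof.* We start with primal clusters. Condition on the collection of clusters that are not simple. On the remaining graph $G$, the law is $\mu_G$ conditioned on all clusters being simple. Let $\mathcal S$ be the set of configurations on $G$ in which all clusters are simple and at least one is large.

Run the heat-bath dynamics of $G$ in $\mathcal S$. Suppress every opening that would leave $\mathcal S$, and kill the chain at every closing that leaves $\mathcal S$. This killed chain is symmetric with respect to $\mu_G$.

Since only openings are suppressed, the chain stays below the heat-bath chain of $\mathbb Z_L^2$ with the same start. So it dies no later than that chain leaves $\mathcal B$. Every function supported on $\mathcal B$ has variance at least half its second moment. The survival probability therefore decays at rate at least $\gamma/2$. By the variational formula,
$$\frac\gamma2\mu_G(f^2\mathbf 1_{\mathcal S})\le\sum_e\mu_G\big((\nabla_ef)^2\,\mathbf 1(\omega\cup e,\ \omega\setminus e\in\mathcal S)\big)+\sum_b\mu_G\big(f^2\,\mathbf 1(\omega\in\mathcal S,\ \omega\setminus b\notin\mathcal S)\big).\tag{5.2}$$

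The edges in the first sum are light. Indeed, let $e$ be a bridge of a simple cluster. Every other edge between the two sides of $e$ is either a long chord or lies within distance $k$ of $e$.

For the second sum let $P$ be the cluster containing $b$. If $b$ is a bridge, both parts of $P$ are simple. So $P$ is large while its parts are not, and $\omega\in\mathcal M_b$.

If $b$ is not a bridge, then $P\setminus b$ violates one of the two conditions.

- Suppose condition 1 fails. Then two bounded faces have merged, and one of them had diameter more than $k/2$. Again $\omega\in\mathcal M_b$.
- Suppose condition 2 fails. The edge $b$ borders a bounded face of $P$, so it becomes a short chord. Thus some other short chord $e$ has become long. Its old circuit used $b$ and can be rerouted around that face. So $\omega'=(\omega\setminus b)\cup e$ has a circuit through $e$ within $Q_k(b)$. The face next to $e$ inside this circuit has diameter more than $k$, since $e$ is long. Hence $\omega'\in\mathcal M_b$.

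In the last case $f(\omega')=f(\omega)$, because the partition into clusters is unchanged. Given $b$, there are at most $Ck^2$ choices of $e$. Summing (5.2) over the conditioning, with the corresponding weights, proves the bound for primal clusters.

For dual clusters, condition on the infinite dual cluster and on all other dual clusters that are not simple. Apply the same argument to the dual configuration, comparing with the free dual square of side $L-1$. Condition 2 does not occur. The edges in the first sum are light: if $e$ joins two distinct clusters, one of them lies in a bounded face of the simple dual cluster containing $e^*$. ∎

**Lemma 5.4.** *There is a map $\omega\mapsto\omega'$ from $\mathcal B\setminus\mathcal T$ to $\mathcal T$ that changes at most three edges and is at most $Ck^6$-to-one.*

*Proof.* For an edge set $Z$, call the clusters of $\omega\setminus Z$ and the dual clusters of $\omega\cup Z$ *pieces*. Choose $Z$ maximal under inclusion such that, for each $e\in Z$, the endvertices of $e$ and of $e^*$ all lie in large pieces. The empty set has this property. The edges of $Z$ incident to a piece are its *joints*.

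*Step 1. Some finite large piece $P$ satisfies condition 1 and has at most three joints.*

Draw the interfaces, but let the two strands cross at each edge of $Z$. The regions of this drawing correspond to the pieces. A finite large piece exists, by the choice of $Z$ if $Z\ne\varnothing$, and because $\omega\in\mathcal B$ otherwise.

Among the connected components of the drawing that contain the outer boundary of a finite large piece, choose an innermost one, $\Gamma$. Every component with a crossing is of this kind. So the components inside the bounded faces of $\Gamma$ are loops lined on the inside by small pieces.

If $\Gamma$ is a loop, let $P$ be the piece lining it on the inside. If $\Gamma$ has $s\ge1$ crossings, Euler's formula gives it $s+1$ bounded faces, with at most $4s$ angles in total. Let $P$ be the piece lining a face with at most three angles. In both cases $P$ is as required.

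Suppose that $P$ is primal; the dual case is symmetric. Let $\omega'$ be $\omega$ with the joints of $P$ closed, so that $P$ is a cluster of $\omega'$. Let $X$ consist of the long chords of $P$ and the edges from $P$ to other large clusters of $\omega'$.

*Step 2. The set $X$ contains the joints of $P$, and $|X|\le60k^2$.*

A joint $e$ that is not a chord leads to another large piece. If it is a chord, it is long, since a circuit of diameter at most $k$ through $e$ would enclose a small dual piece at $e^*$.

Now let $e\in X\setminus Z$. It is closed in $\omega$. Both its endvertices lie in large pieces, because a small piece has no joints and is itself a cluster of $\omega'$. By maximality of $Z$, an endvertex of $e^*$ lies in a small dual cluster $D$ of $\omega\cup Z\cup e$.

The other endvertex of $e^*$ is not in $D$. Otherwise a small dual circuit would surround the piece of an endvertex of $e$. Hence $e$ lies on a circuit of $\omega\cup Z\cup e$ bordering $D$, and this circuit has diameter at most $k$.

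If the circuit had no edge of $Z$, then $e$ would be a short chord of $P$. So, walking along it from $P$ away from $e$, we meet a first edge of $Z$, which is a joint of $P$. Thus all of $X$ lies within distance $k$ of at most three edges, and $|X|\le60k^2$. In particular $P$ is simple and $\omega'\in\mathcal T$.

*Step 3. Counting preimages.*

Since $\omega\notin\mathcal T$, every large simple cluster or dual cluster of $\omega'$ is incident to a changed edge. So there are at most twelve of them. The pair $(\omega',P)$ determines $X$, and $\omega$ differs from $\omega'$ in at most three edges of $X$. This leaves at most $12(60k^2+1)^3$ possibilities. ∎

### 5.2. Proof of Theorem 1.1

Only the lower bound remains. Lemmas 5.1–5.3 give
$$\mu(f^2\mathbf 1_{\mathcal T})\le C\gamma^{-1}(k^9\lambda+k^2L^{-3}).$$

Let $\omega\mapsto\omega'$ be the map of Lemma 5.4. A fraction at least $q^{-3}$ of the colorings compatible with $\omega$ is also compatible with $\omega'$. For these colorings $\nu(\sigma,\omega)\le C\nu(\sigma,\omega')$, and
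$$f(\omega)^2\le3\big(f(\omega)-g(\sigma)\big)^2+3\big(g(\sigma)-f(\omega')\big)^2+3f(\omega')^2.$$
Summing and using (5.1), we get
$$\mu(f^2\mathbf 1_{\mathcal B})\le Ck^6\big(\lambda+\mu(f^2\mathbf 1_{\mathcal T})\big).$$

Put $f_0=f\mathbf 1_{\mathcal B^c}$. Every transition within $\mathcal B^c$ changes a light edge. If opening $b$ leads from $\omega\notin\mathcal B$ into $\mathcal B$, then one of the two merging clusters has diameter between $k/3$ and $k$, so $\omega\in\mathcal M_b$. Therefore
$$\gamma\,\mathrm{Var}(f_0)\le\mathcal E(f_0)\le\mathcal E_\circ+C\sum_b\mu(f^2\mathbf 1_{\mathcal M_b})\le C(k^7\lambda+L^{-3}).$$

Combining these estimates with (4.3) gives
$$\frac12\le\mathrm{Var}(f)\le2\,\mathrm{Var}(f_0)+2\mu(f^2\mathbf 1_{\mathcal B})\le C\lambda L\log^{20}L+CL^{-2}\log^{13}L.$$
Hence $\lambda\ge c/(L\log^{20}L)$ for large $L$. The remaining finitely many values of $L$ are covered by adjusting the constants. ∎
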